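\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{construction}{Construction}
\newcommand\CC{\mathcal C}
\newcommand\KK{\mathcal K}
\newcommand\acl{\operatorname{acl}}
\newcommand\ov{\overline}

\begin{document}
\title{Universal graphs with forbidden subgraphs:\\ solidity, hairy balls, and undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Fix a finite set $\CC$ of finite graphs, the \emph{constraints}. An \emph{embedding} of graphs is an injection carrying edges to edges, and a graph is \emph{$\CC$-free} if no constraint embeds in it. A countable $\CC$-free graph is \emph{weakly universal} if every countable $\CC$-free graph embeds in it, and \emph{strongly universal} if the embeddings can be taken onto induced subgraphs. When $\CC=\{C\}$ we say $C$-free. The question of which constraints allow a universal graph goes back to \cite{kp,kmp}. Cherlin and Shelah answered it for trees. A \emph{near-path} is a path with one pendant edge attached at an interior vertex.

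\begin{fact}[\cite{cs07}, with existence from \cite{kmp,ct}]\label{tree}
A finite tree allows a weakly universal graph if and only if it allows a strongly universal graph, if and only if it is a path or a near-path.
\end{fact}

They proposed two conjectures about a finite connected graph $C$ which allows a universal graph. The \emph{Solidity Conjecture} says that every block of $C$ is complete. The \emph{Reduction Conjecture} says that the underlying tree of $C$, in which the blocks are the vertices and two blocks are adjacent when they meet, also allows a universal graph. They also raised again the question, from \cite{css}, of whether an algorithm can recognize the finite sets of connected constraints which allow a universal graph. We prove the first conjecture, refute the second, and show that there is no such algorithm.

\begin{theorem}[Solidity]\label{solid}
If a finite graph $C$ has an incomplete block, then there is no weakly universal $C$-free graph.
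\end{theorem}

F\"uredi and Komj\'ath \cite{fk} proved this for $2$-connected graphs, and more generally when the incomplete block embeds in no other block. Cherlin and Shelah \cite{cs16} later proved it when the tree of blocks is a path. Since a connected triangle-free graph with complete blocks is a tree, Theorem \ref{solid} extends Fact \ref{tree} to all connected triangle-free constraints.

\begin{theorem}\label{trianglefree}
For a finite connected triangle-free graph $C$, the following are equivalent.
\begin{enumerate}
\item There is a weakly universal $C$-free graph.
\item There is a strongly universal $C$-free graph.
\item $C$ is a path or a near-path.
\end{enumerate}
\end{theorem}

Once triangles are present, there are many more favorable constraints. A \emph{hairy ball} is a finite complete graph with one finite path, possibly of length $0$, attached by an end to each vertex. We call these paths \emph{whiskers}. The next result answers the Hairy Ball Problem of Cherlin \cite{ch}.

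\begin{theorem}\label{hairy}
For every hairy ball $C$ there is a strongly universal $C$-free graph.
\end{theorem}

The hairy ball consisting of $K_4$ with a pendant edge at each vertex has underlying tree $K_{1,4}$. By Fact \ref{tree} it is a counterexample to the Reduction Conjecture.

Finally we consider finite sets of constraints. The decision problem is known to be solvable when one constraint is a star, and unsolvable if one forbids \emph{induced} subgraphs \cite{ch}. The problem as originally posed is recorded as open in \cite{cs16,hn}.

\begin{theorem}\label{undec}
No algorithm decides, given a finite set $\CC$ of finite connected graphs, whether there is a weakly universal $\CC$-free graph, and the same holds for strong universality. Both problems are $\Pi^1_1$-hard, and the second is $\Pi^1_1$-complete.
\end{theorem}

We use the following results of Cherlin, Shelah and Shi. A $\CC$-free graph $M$ is \emph{existentially complete} if every existential statement with parameters in $M$ which holds in a $\CC$-free graph containing $M$ as an induced subgraph already holds in $M$. For $A\subseteq M$, the algebraic closure $\acl(A)$ is the union of the finite sets defined by existential formulas over $A$.

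\begin{fact}[{\cite[Theorems 1--4]{css}}]\label{css}
Let $\CC$ be a finite set of finite connected graphs. The existentially complete $\CC$-free graphs are the models of a first order theory $T^*_\CC$.
\begin{enumerate}
\item If $\acl(A)$ is finite for every finite subset $A$ of every model of $T^*_\CC$, then there is a strongly universal $\CC$-free graph.
\item There is a strongly universal $\CC$-free graph if and only if only countably many existential types of finite tuples are realized in countable models of $T^*_\CC$.
\item If $\CC$ is closed under homomorphic images, then there is a strongly universal $\CC$-free graph.
\end{enumerate}
\end{fact}

In \S\ref{s:cluster} we give a reduction which discards everything outside one cluster of large blocks. In \S\ref{s:solid} we apply the hypergraph method of \cite{fk} to that cluster and obtain Theorem \ref{solid}. Theorem \ref{hairy} is proved in \S\ref{s:hairy}. For Theorem \ref{undec}, we code relational structures by graphs in \S\ref{s:code} and simulate counter machines in \S\ref{s:machine}. These three parts can be read independently. The open cases are listed in \S\ref{s:left}.

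\section{Isolating a cluster}\label{s:cluster}

The blocks of a graph are its maximal $2$-connected subgraphs and its bridges. We write $|G|$ for the order of $G$.

\begin{definition}
For $n\ge3$, an \emph{$n$-cluster} of a graph is a connected component of the union of its blocks of order at least $n$.
\end{definition}

Distinct $n$-clusters are disjoint. If $Q$ is an $n$-cluster of some graph, then any copy of $Q$ in any graph lies inside a single $n$-cluster.

The following reduction combines the pruning of \cite{cs07} with the suspension used for local pruning in \cite{cs16}. The new point is to suspend by a clique whose order is a transversal number. Counting then excludes all unintended embeddings at once.

\begin{proposition}\label{isolate}
Let $Q$ be an $n$-cluster of a finite graph $C$. If there is a universal $C$-free graph, weak or strong, then there is a universal $Q$-free graph in the same sense.
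\end{proposition}

\begin{proof}
Let $Z$ be a smallest set of vertices meeting every copy of $Q$ in $C-V(Q)$, and put $m=|Z|$. A set meeting every copy of $Q$ in $C$ needs one vertex in $Q$ and $m$ outside it. Thus
\begin{equation}\label{transversal}
\text{no set of $m$ vertices meets every copy of $Q$ in $C$.}
\end{equation}

Let $D$ be obtained from $C-Z$ by deleting the edges of $Q$. A copy of $Q$ in $C$ lies either in the cluster $Q$, or in another cluster, in which case it meets $Z$. So $D$ is $Q$-free.

For $v\in Q$ let $D_v$ be the component of $D$ containing $v$, rooted at $v$. These components are distinct, because $Q$ is a connected union of blocks. Every block of $D_v$ containing $v$ has order less than $n$, because $Q$ is an entire cluster. Let $F$ be the union of the remaining components of $D$.

Given a countable $Q$-free graph $G$, form $G^+$ by attaching infinitely many copies of each $D_v$ by their roots to each vertex of $G$, and adding infinitely many disjoint copies of $F$. Each $n$-cluster of $G^+$ lies in $G$ or in one of these copies, so $G^+$ is $Q$-free. Form $G^*$ by adding $m$ vertices, adjacent to each other and to all of $G^+$. These $m$ vertices meet every copy of $Q$ in $G^*$, so $G^*$ is $C$-free by \eqref{transversal}.

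Let $U$ be a universal $C$-free graph. Consider the cliques $K$ of order $m$ in $U$ whose common neighborhood $N_K$ contains infinitely many disjoint copies of $F$. (If $m=0$ then $N_K=U$.) Let $U_K$ be the graph induced on those $x\in N_K$ such that, for every $v\in Q$, there are infinitely many copies of $D_v$ in $N_K$ rooted at $x$ and otherwise disjoint.

A copy of $Q$ in $U_K$ would extend, one component of $D$ at a time, to a copy of $C-Z$ in $N_K$, and then to a copy of $C$ by sending $Z$ to $K$. So each $U_K$ is $Q$-free. As $Q$ is connected, the disjoint union of the $U_K$ is a countable $Q$-free graph. It is universal in the required sense, since any embedding of $G^*$ in $U$ carries $G$ into some $U_K$.
\end{proof}

\section{Solidity}\label{s:solid}

Suppose $C$ has an incomplete block $B$, and put $n=|B|\ge4$. Let $Q$ be the $n$-cluster containing $B$. By Proposition \ref{isolate} it suffices to show that there is no weakly universal $Q$-free graph. What we have gained is that no block of $Q$ is smaller than $B$.

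We use a variant of the construction of F\"uredi and Komj\'ath \cite{fk}, with cliques attached to the vertices as in \cite[\S1]{cs16}. Put $q=|Q|$ and $k=n-2\ge2$. Let $b$ bound the order of a ball of radius $q$ in any graph of maximal degree at most $(2k+2)k$.

\begin{construction}
We define finite graphs $\Gamma_s$, for finite binary strings $s$. Each is an edge-disjoint union of \emph{marked} cliques of order $n-1$, possibly with isolated vertices. Start with an independent set $V_0$ of $2kb$ vertices.

Given $\Gamma_s$, choose $2k$ vertices at pairwise distance greater than $q$, each of which has been chosen fewer than $2k$ times at earlier steps. Split them into two sets $X,X'$ of size $k$. To form $\Gamma_{s0}$, add two new vertices $y,y'$ and make $X\cup\{y\}$ and $X'\cup\{y'\}$ marked cliques. To form $\Gamma_{s1}$, do the same with $y=y'$, using the same sets $X,X'$.

For an infinite binary string $\epsilon$, take the union of the $\Gamma_s$ over the initial segments $s$ of $\epsilon$, and attach to each vertex $x$ of this union a new clique $K_x$ of order $q-1$, meeting the union only in $x$. This gives $\Gamma^\epsilon$.
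\end{construction}

The required choices are always possible. Each vertex of $\Gamma_s$ lies in at most $2k+2$ marked cliques, so its degree is at most $(2k+2)k$. Each step uses up $2k$ opportunities to choose a vertex and creates at least $2k$ new ones. So at least $2kb$ vertices remain eligible at every step, and we can pick $2k$ of them greedily.

\begin{lemma}
$\Gamma^\epsilon$ is $Q$-free.
\end{lemma}

\begin{proof}
We first check, by induction, that every cycle of length at most $q$ in $\Gamma_s$ lies in a marked clique. A cycle using both old and new edges contains an old path joining two distinct vertices of $X\cup X'$, so it has length greater than $q$. A cycle of new edges lies in one of the two new cliques, since they share at most one vertex.

Any two edges of a $2$-connected graph lie on a common cycle. Hence each block of a copy of $Q$ in $\Gamma^\epsilon$ lies in a marked clique or in some $K_x$. The marked cliques are too small. The cliques $K_x$ are pairwise disjoint, so the whole copy lies in one of them. But $|K_x|<q$.
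\end{proof}

\begin{lemma}\label{rigid}
Let $f,f'$ embed $\Gamma^\epsilon,\Gamma^{\epsilon'}$ in a $Q$-free graph $U$. Suppose that $X\cup\{y\}$ and $X\cup\{y'\}$ are marked cliques of $\Gamma^\epsilon$ and $\Gamma^{\epsilon'}$ respectively, with $|X|=k$, and that $f,f'$ agree on $X$. Then $f(y)=f'(y')$.
\end{lemma}

\begin{proof}
Otherwise $I=f[X]\cup\{f(y),f'(y')\}$ has $n$ vertices and lacks at most one edge. As $B$ is incomplete, there is an embedding $g$ of $B$ into $I$. Each $w\in I$ lies in a clique $L_w$ of order $q-1$, the image of an attached clique under $f$ or $f'$. Since $k\ge2$, this clique misses at least one vertex of $f[X]$.

Each component of $Q-E(B)$ contains exactly one vertex $v$ of $B$. We extend $g$ one vertex at a time, sending the rest of that component into $L_{g(v)}$. Whenever a vertex remains to be placed, at most $q-1$ vertices of $U$ have been used, and one of these lies outside $L_{g(v)}$. So $L_{g(v)}$ still has an unused vertex. Thus $Q$ embeds in $U$, a contradiction.
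\end{proof}

\begin{proof}[Proof of Theorem \ref{solid}]
Suppose every $\Gamma^\epsilon$ embeds in a countable $Q$-free graph. Then for some $\epsilon\ne\epsilon'$ the embeddings $f,f'$ agree on the finite set $V_0$. Let $s$ be the longest common initial segment of $\epsilon$ and $\epsilon'$. By Lemma \ref{rigid} and induction, $f$ and $f'$ agree on $\Gamma_s$.

At the next step, the sets $X,X'$ are completed by two distinct vertices in one graph and by a single vertex in the other. By Lemma \ref{rigid}, the two distinct vertices have the same image, which is impossible.
\end{proof}

Theorem \ref{trianglefree} follows, as explained in the introduction.

\section{Hairy balls}\label{s:hairy}

Let $C$ be a hairy ball with central clique $K_n$, and let $M$ be a model of $T^*_C$. By Fact \ref{css}(1) it suffices to show that finite subsets of $M$ have finite algebraic closure. Passing to an elementary extension, we may assume that $M$ is $\omega$-saturated; it need not be countable.

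For a set $W$ of vertices, let $\partial W$ be the set of vertices outside $W$ with a neighbor in $W$, and put $\ov W=W\cup\partial W$. Two sets \emph{touch} if they meet or are joined by an edge.

\subsection{Two general lemmas}

A \emph{ray} is a one-way infinite path. A set $Z$ \emph{blocks} a set $S$ if every ray starting in $S$ meets $Z$. In an $\omega$-saturated graph, if arbitrarily long paths start at a given vertex and avoid a given finite set, then some ray does so. We need the following form of Menger's theorem.

\begin{lemma}\label{menger}
Let $S$ be a finite set of vertices in an $\omega$-saturated graph $G$. If no set of fewer than $r$ vertices blocks $S$, then there are $r$ disjoint rays starting in $S$.
\end{lemma}

\begin{proof}
Saturation is preserved by deleting finitely many vertices, or by adding finitely many vertices of finite degree. Adding $r$ new vertices adjacent to all of $S$, and using them in place of $S$, we may assume $|S|=r$. Call a finite set \emph{linked} if no smaller set blocks it.

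We use induction on $r$, the case $r=0$ being trivial. It suffices to show that each $s\in S$ has a neighbor $t\notin S$ such that $(S\setminus\{s\})\cup\{t\}$ is linked in $G-s$. Indeed, repeating this step cyclically at the $r$ current endpoints produces the rays.

Put $S'=S\setminus\{s\}$. This set is linked in $G-s$, so there are disjoint rays $R_1,\dots,R_{r-1}$ from $S'$ in $G-s$. Also $s$ has a neighbor outside $S$, as otherwise $S'$ would block $S$.

Suppose no neighbor $t\notin S$ is suitable. Then for each such $t$ there are a number $d$ and a set $Z_t$ of at most $r-1$ vertices meeting every path of length $d$ in $G-s$ that starts in $S'\cup\{t\}$. By saturation one $d$ works for all $t$. Thus $Z_t$ consists of one vertex from the initial segment of length $d$ of each $R_i$, and the union $Z$ of the $Z_t$ is finite. Let $Z^*$ consist of the last vertex of $Z$ on each $R_i$.

Let $P$ be a ray in $G-s$ starting in $S'$ or at a neighbor of $s$. It meets $Z$; let $z$ be its last vertex in $Z$, say $z\in R_i$. If $z\notin Z^*$, then some $Z_t$ meets $R_i$ only after $z$. Following $R_i$ to $z$ and then following $P$, we find a ray from $S'$ in $G-s$ avoiding $Z_t$, which is impossible. So $P$ meets $Z^*$.

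Every ray from $S$ in $G$ has such a tail $P$. Hence $Z^*$ blocks $S$, although $|Z^*|=r-1$.
\end{proof}

For disjoint sets $F,X$, a \emph{copy of $F$ over $X$} is the image of $F$ under an embedding of the graph induced on $F\cup X$ which fixes $X$ pointwise. The next lemma follows the usual analysis of graphs without long paths; compare \cite{kmp,css}.

\begin{lemma}\label{shallow}
Let $W\subseteq M$ contain only paths of bounded length, and let $X_0$ be a finite set containing $\partial W$. There is a finite set $X$, with $X_0\subseteq X\subseteq X_0\cup W$, such that every $F\subseteq W\setminus X$ of size at most $|C|$ has infinitely many disjoint copies over $X$ in $W\setminus X$.
\end{lemma}

\begin{proof}
We use induction on the greatest order of a path in $W$, the empty case being trivial. Call two components of $W$ disjoint from $X_0$ \emph{similar} if they have the same induced subgraphs of order at most $|C|$, up to isomorphism over $X_0$. There are finitely many similarity classes. Call a component \emph{exceptional} if it meets $X_0$ or its class is finite. There are finitely many exceptional components.

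Remove a longest path from each exceptional component and add its vertices to $X_0$. Let $W'$ be what remains of these components. Any two longest paths of a connected graph meet, so induction applies to $W'$ and the enlarged $X_0$, and gives a set $X$.

Now take $F\subseteq W\setminus X$ of size at most $|C|$. Its part in $W'$ has the required copies. Its part in a nonexceptional component has neighbors in $X$ only within $\partial W$, and so has a copy over $X$ in every similar component. No edges join these parts, so we may combine their copies.
\end{proof}

\subsection{Regions}

Let $K$ be a copy of $K_n$ in $M$, and let $r(K)$ be the least size of a set blocking $K$. There cannot be $n$ disjoint rays from $K$, as $M$ is $C$-free. So $r(K)<n$ by Lemma \ref{menger}. Fix $r(K)$ disjoint rays from $K$. Every blocking set of size $r(K)$ has exactly one vertex on each of them. Choose such a set $Z$ for which the sum of the positions of these vertices along the rays is least.

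\begin{definition}
The \emph{region} $W_K$ is the component of $M-Z$ containing $K\setminus Z$.
\end{definition}

The region contains no ray, so by saturation its paths have bounded length. Each of the chosen rays runs inside $W_K$ until it reaches $Z$, and afterwards stays outside $W_K\cup Z$. It follows that $\partial W_K=Z$ and $K\subseteq\ov{W_K}$. We call the parts of these rays from $Z$ onward the \emph{exits} of the region.

A \emph{separation} is a pair $(A,B)$ of sets covering $M$ with no edge between $A\setminus B$ and $B\setminus A$. Its \emph{order} is $|A\cap B|$. We use the standard fact that for two separations $(A,B)$ and $(A',B')$ of finite order, the separations $(A\cap A',B\cup B')$ and $(A\cup A',B\cap B')$ have the same total order as the original pair. Associate with $K$ the separation $(\ov{W_K},M\setminus W_K)$. It has the following minimality property.
\begin{equation}\label{minimal}
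\begin{minipage}{0.82\linewidth}
A separation $(A,B)$ of order at most $r(K)$ with $K\subseteq A\subseteq\ov{W_K}$ is the one associated with $K$.
\end{minipage}
\end{equation}
Indeed, $A\cap B$ blocks $K$ and meets each chosen ray no later than $Z$ does. Hence $A\cap B=Z$, and then $A$ contains the connected set $W_K$.

\begin{lemma}\label{laminar}
\leavevmode
\begin{enumerate}
\item If $K'$ is a copy of $K_n$ in $\ov{W_K}$, then $W_{K'}\subseteq W_K$ and $r(K')\le r(K)$.
\item If two regions touch, then one contains the other.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(A,B)$ and $(A',B')$ be associated with $K$ and $K'$, with orders $r$ and $r'$.

(1) Here $\partial W_K$ blocks $K'$, so $r'\le r$. The set $A\cup A'$ contains no ray, since a tail of such a ray would lie in one of the two regions. Hence $(A\cup A',B\cap B')$ has order at least $r$. So $(A\cap A',B\cup B')$ has order at most $r'$, and \eqref{minimal} for $K'$ gives $B\subseteq B'$. That is, $W_{K'}\subseteq W_K$.

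(2) If $K'$ meets $W_K$, or $K$ meets $W_{K'}$, then (1) applies. Otherwise $K\subseteq A\cap B'$ and $K'\subseteq A'\cap B$. The separations $(A\cap B',B\cup A')$ and $(A'\cap B,B'\cup A)$ have total order $r+r'$. By symmetry we may suppose that the first has order at most $r$. Then \eqref{minimal} gives $A\subseteq B'$, so the regions do not touch.
\end{proof}

By Lemma \ref{laminar}(2), lying in a common region is an equivalence relation on the union of the regions. We call its classes \emph{territories}. A finite subset of a territory lies in a single region. A boundary vertex of a region lies either in the same territory as the region or in no territory.

A territory need not have a largest region, but a sufficiently large one will serve.

\begin{lemma}\label{wide}
Every nonempty finite subset of a territory lies in a region $W'$ with the following property. For each region $W\supseteq W'$, the vertices of $\partial W'\setminus\partial W$ are the starting points of disjoint paths of length $|C|$ whose other vertices lie in $W'$.
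\end{lemma}

\begin{proof}
Among the regions containing the given set, choose $W^0$ with $r=|\partial W^0|$ as large as possible, and let $R_1,\dots,R_r$ be its exits. By Lemma \ref{laminar}, the regions $W\supseteq W^0$ form a chain, and all have $|\partial W|=r$.

Each $R_i$ starts in $\ov W$ and is not contained in $W$. So it meets $\partial W$, necessarily in just one vertex, at a position $p_i(W)$, and its earlier vertices lie in $W$. The functions $p_i$ are nondecreasing along the chain. Choose $W'$ in the chain so that, for each $i$, either $p_i(W')\ge|C|$ or $p_i(W')$ is the largest value of $p_i$.

If $W\supseteq W'$, a vertex of $\partial W'\setminus\partial W$ lies on some $R_i$ with $p_i(W)>p_i(W')$. Then $p_i(W')\ge|C|$, and we follow $R_i$ backwards.
\end{proof}

\subsection{The closure of a finite set}

\begin{construction}
Let $A_0\subseteq M$ be finite. For each territory $Y$ meeting $A_0$, choose a region $W_Y\supseteq A_0\cap Y$ by Lemma \ref{wide}. Apply Lemma \ref{shallow} to $W_Y$ and $\partial W_Y\cup(A_0\cap Y)$, obtaining a finite set $X_Y\subseteq\ov{W_Y}$. Let $X$ be the union of $A_0$ and the sets $X_Y$. Let $M^*$ be the union of infinitely many copies of $M$, identified over $X$ and with no further edges.
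\end{construction}

If a territory $Y$ misses $A_0$, it misses $X$. Otherwise $X\cap Y\subseteq X_Y=X\cap\ov{W_Y}$.

\begin{lemma}\label{amalgam}
$M^*$ is $C$-free.
\end{lemma}

\begin{proof}
Suppose $C\subseteq M^*$. Its central clique $K$ lies in one copy of $M$, which we identify with $M$. Put $W=W_K$, and let $Y$ be the territory containing $W$. We shall find a copy of $C$ in $M$.

\smallskip\noindent\emph{Case 1: $Y$ misses $A_0$, or $W\not\subseteq W_Y$.}
Put $W'=W_Y$ if $Y$ meets $A_0$ and $W_Y\subsetneq W$. Otherwise put $W'=\emptyset$; in that event $W$ misses $X$, by Lemma \ref{laminar}(2). In either event $W''=W\setminus\ov{W'}$ misses $X$, and $K$ misses $W'$ by Lemma \ref{laminar}(1).

All neighbors in $M^*$ of vertices of $W''$ lie in $M$. Cut off each whisker after its first vertex outside $W''$, if it has one. The retained pieces lie in $M$, and each such first vertex lies in $\partial W$ or in $\partial W'\setminus\partial W$. Continue the whiskers of the first kind along the exits of $W$, and those of the second kind along the paths given by Lemma \ref{wide}. The added vertices lie outside $\ov W$ and inside $W'$ respectively, so all these paths are disjoint. This gives a copy of $C$ in $M$.

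\smallskip\noindent\emph{Case 2: $W\subseteq W_Y$.}
Let $W^*$ be the union of the copies of $W_Y$ in $M^*$. As $\partial W_Y\subseteq X$, the boundary of $W^*$ in $M^*$ is $\partial W_Y$. Cut off each whisker after its first vertex outside $W^*$, if it has one, obtaining a subgraph $C_0$ of $C$.

The vertices of $C_0\setminus X$ fall into pieces lying in different copies of $W_Y$, with no edges between them. By Lemma \ref{shallow} we can replace these pieces by disjoint copies over $X_Y$ in $W_Y\setminus X_Y$. Thus $C_0$ embeds into $\ov{W_Y}$, with its vertices in $X$ fixed.

Let $K'$ be the image of $K$. By Lemma \ref{laminar}(1), $W_{K'}\subseteq W_Y$. So the image of each shortened whisker contains a vertex outside $W_{K'}$. Follow the image of every whisker only as far as its first vertex outside $W_{K'}$, if it has one, and continue from there along an exit of $W_{K'}$. Again we obtain a copy of $C$ in $M$.
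\end{proof}

\begin{proof}[Proof of Theorem \ref{hairy}]
An existential formula over $X$ satisfied by a vertex of $M\setminus X$ has infinitely many solutions in $M^*$. By Lemma \ref{amalgam} and existential completeness, it has infinitely many in $M$. So $\acl(A_0)\subseteq X$ is finite, and Fact \ref{css}(1) applies.
\end{proof}

\section{Coding structures by graphs}\label{s:code}

Here a \emph{structure} is a countable set with finitely many unary relations and finitely many irreflexive binary relations. Embeddings are injections preserving the relations, though not necessarily their negations. A structure is connected if its binary relations connect it. A member of a class is weakly universal if all members embed in it.

Cherlin and Shi \cite{csh} reduced universality problems for relational structures to problems about vertex-colored graphs. We need to reach uncolored graphs. Replacing points by homomorphism-incompressible graphs is a standard device \cite{hell}. The difficulty here is to accommodate the graphs that contain only fragments of the coding.

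\begin{proposition}\label{code}
Let $\KK$ be the class of structures omitting a given finite set of finite connected structures. One can compute a finite set $\CC$ of finite connected graphs for which the following are equivalent.
\begin{enumerate}
\item $\KK$ has a weakly universal member.
\item There is a weakly universal $\CC$-free graph.
\item There is a strongly universal $\CC$-free graph.
\end{enumerate}
\end{proposition}

Let $I$ contain one index $P$ for each unary symbol $P$, and two indices $R^+,R^-$ for each binary symbol $R$. Adding unused indices, assume $|I|\ge2$. Take disjoint odd cycles $H_i$ ($i\in I$) of distinct lengths at least $5$, and form $H$ by adding all edges between different cycles.

The graph $H$ is connected, and each edge lies in a triangle. Deleting any vertex lowers its chromatic number, so every homomorphism $H\to H$ is an automorphism. Automorphisms preserve each $H_i$, since these are the components of the complement, and they can rotate the cycles independently.

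\begin{construction}
We impose the following conditions on a graph $G$.
\begin{itemize}
\item[(C1)] Every homomorphism $H\to G$ is an isomorphism onto an induced subgraph.
\end{itemize}
Call these subgraphs \emph{cells}. Each cell $u$ is divided canonically into cycles $u_i$ ($i\in I$).
\begin{itemize}
\item[(C2)] Distinct cells are at distance at least $3$.
\item[(C3)] Each $u_i$ has at most one vertex with a neighbor outside $u$, and no edge leaving a cell lies in a triangle.
\end{itemize}
Define a structure $G^\circ$ on the set of cells. Let $P(u)$ hold if $u_P$ has a neighbor outside $u$. For $u\ne v$, let $R(u,v)$ hold if a path of length $3$ joins $u_{R^+}$ to $v_{R^-}$.
\begin{itemize}
\item[(C4)] $G^\circ\in\KK$.
\end{itemize}
An embedding $G_1\to G_2$, where $G_2$ satisfies (C1)--(C3), induces an embedding $G_1^\circ\to G_2^\circ$. So the conditions pass to subgraphs. A graph violating them has a connected subgraph of computably bounded order which violates them. Let $\CC$ consist of all connected violating graphs up to that order. The $\CC$-free graphs are then exactly those satisfying (C1)--(C4).
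\end{construction}

\begin{proof}[Proof of Proposition \ref{code}]
The implication (3)$\Rightarrow$(2) is trivial. Fix one vertex of each $H_i$, called \emph{port $i$}.

(2)$\Rightarrow$(1). For $A\in\KK$, take a copy $H^a$ of $H$ for each $a\in A$. If $P(a)$ holds, attach a pendant edge to port $P$ of $H^a$. If $R(a,b)$ holds, join port $R^+$ of $H^a$ to port $R^-$ of $H^b$ by a new path of length $3$. Call the result $A^\#$.

The added edges lie in no triangle, so every homomorphism from $H$ lands in one $H^a$. It follows that $A^\#$ is $\CC$-free and $(A^\#)^\circ\cong A$. Hence if $U$ is a weakly universal $\CC$-free graph, then $U^\circ$ is weakly universal in $\KK$.

(1)$\Rightarrow$(3). Let $A$ be weakly universal in $\KK$. Apply Fact \ref{css}(3) to the homomorphic images of $H$. This gives a countable graph $V$ which admits no homomorphism from $H$, and in which every countable graph with that property embeds.

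Let $\Lambda$ consist of a symbol $*$ and all pairs $(a,i)\in A\times I$, except the pairs $(a,P)$ for which $P(a)$ fails. Call two elements of $\Lambda$ \emph{incompatible} if they are equal and differ from $*$, or if they are $(a,R^+)$ and $(b,R^-)$ with $a\ne b$ and $R(a,b)$ false. Consider countable graphs with vertices labeled by $V\times\Lambda$, such that the labels of adjacent vertices are adjacent in $V$ and compatible in $\Lambda$. There is such a graph $J$ containing all the others as induced subgraphs, with labels preserved. To obtain it, take infinitely many vertices with each label and insert each permitted edge independently with probability $1/2$. The usual extension argument for the random graph then applies almost surely.

Let $U$ consist of $J$ and a copy $H^a$ of $H$ for each $a\in A$, with port $i$ of $H^a$ joined to all vertices of $J$ whose second label is $(a,i)$. A vertex of $J$ has at most one neighbor outside $J$, and the neighbors in $J$ of a port are independent. So these joining edges lie in no triangle. There is no homomorphism $H\to J$, since $J$ maps to $V$. Hence the cells of $U$ are the $H^a$, and (C1)--(C3) hold. The definition of $\Lambda$ and of compatibility shows that $U^\circ$ embeds in $A$. Thus $U$ is $\CC$-free.

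Now let $G$ be any countable $\CC$-free graph, and fix an embedding $e:G^\circ\to A$. Let $G_0$ be the part of $G$ outside the cells. It admits no homomorphism from $H$, so it embeds in $V$. This gives its first labels.

By (C2) and (C3), a vertex of $G_0$ has at most one neighbor in a cell. Give it the second label $(e(u),i)$ if this neighbor lies in $u_i$, and $*$ if there is none. These labels belong to $\Lambda$, and adjacent vertices have compatible labels, by (C3) and the definition of $G^\circ$.

Embed $G_0$ in $J$ as a labeled induced subgraph. Map each cell $u$ isomorphically onto $H^{e(u)}$, rotating its cycles so that the vertices with outside neighbors go to ports. Together these maps embed $G$ as an induced subgraph of $U$.
\end{proof}

\section{Machines}\label{s:machine}

A \emph{counter machine} has finitely many states and counters $1,\dots,k$. Each state carries one of four instructions:
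\begin{itemize}
\item increment a counter and pass to a given state;
\item test a counter, passing to one given state if it is zero, and otherwise decrementing it and passing to another;
\item choose between two distinct next states;
\item stop.
\end{itemize}
Deterministic machines of this kind can compute all computable functions \cite{minsky}. We allow the counters to take the value $\infty$, with $\infty\pm1=\infty$. A \emph{configuration} consists of a state and counter values. A \emph{run} is a finite or infinite sequence of configurations obeying the instructions, starting from any configuration.

\begin{lemma}\label{program}
From a nonempty primitive recursive tree $S\subseteq\omega^{<\omega}$ one can compute a machine with the following properties. If $S$ has no infinite branch, the machine has only countably many runs. If $S$ has an infinite branch, it has uncountably many infinite runs from some configuration with finite counter values.
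\end{lemma}

\begin{proof}
Let $T$ be the tree of initial segments of the binary strings
\[
0^{n_1}1e_1\,0^{n_2}1e_2\cdots0^{n_p}1e_p\,0^m,
\qquad (n_1,\dots,n_p)\in S,\quad e_i\in\{0,1\},\quad m\ge0 .
\]
Membership in $T$ is decidable. Moreover $T$ has uncountably many infinite branches exactly when $S$ has an infinite branch. The machine repeats the following steps, and its only choice instruction is in (iii).
\begin{itemize}
\item[(i)] Decrement every counter but the first until it is zero.
\item[(ii)] Copy the value $v$ of the first counter. Using the copy, decide whether $v$ has binary numeral $1s$ with $s\in T$, and stop if it does not.
\item[(iii)] Choose $e\in\{0,1\}$, replace $v$ by $2v+e$, and return to (i).
\end{itemize}

A run is determined by its initial configuration, its length and its choices. So only countably many runs make finitely many choices. Consider a run making infinitely many. After its first choice it passes through (i) and (ii). Both terminate, so all counters are then finite. From that point on its choices trace an infinite branch of $T$. This proves the first assertion. For the second, start at (i) with $v=1$ and the other counters zero.
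\end{proof}

We represent a counter value by the distance between two pointers along a path. The paths themselves will have only countably many shapes, so the only source of uncountably many possibilities will be the choices made by the machine.

\begin{construction}
Given a machine, take a unary symbol for each state, and binary symbols $\sigma,\rho_0,\dots,\rho_k,N$. We impose three conditions on a structure.
\begin{itemize}
\item[(K1)] $\sigma$ is a partial injection, each $\rho_j$ is a partial function, and no element has two states.
\item[(K2)] An element in the domain or range of $\sigma$, or in the range of some $\rho_j$, has no state and is in the domain of no $\rho_j$.
\end{itemize}
Call the values $\rho_j(t)$ the \emph{pointers} of $t$. Let $t,t'$ be distinct elements, each having a state and all $k+1$ pointers. The pair $(t,t')$ is \emph{legal} if it carries out the instruction for the state of $t$, in the following sense.
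\begin{itemize}
\item To increment counter $j$, we require $\rho_j(t')=\sigma(\rho_j(t))\ne\rho_0(t)$.
\item To test counter $j$, we take the zero branch if $\rho_j(t)=\rho_0(t)$. Otherwise we take the other branch and require $\sigma(\rho_j(t'))=\rho_j(t)$.
\item For a choice, either next state is allowed. For a stop, no pair is legal.
\end{itemize}
In each case $t'$ must have the appropriate next state, and all pointers other than the one incremented or decremented must be the same for $t$ and $t'$.
\begin{itemize}
\item[(K3)] For each $t$ there is at most one $t'$ such that $N(t,t')$ holds and $(t,t')$ is legal.
\end{itemize}
When this $t'$ exists we call it $\nu(t)$. Let $\KK$ be the class of structures satisfying (K1)--(K3).
\end{construction}

Embeddings between structures satisfying (K1) preserve legality. Every violation of the conditions is witnessed on a connected substructure with at most $3(k+2)$ elements. So $\KK$ is defined by a computable finite set of connected forbidden structures, as required in Proposition \ref{code}.

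Give counter $j$ of $t$ the least value $d$ with $\sigma^d(\rho_0(t))=\rho_j(t)$, or the value $\infty$ if there is no such $d$. Since $\sigma$ is injective and an increment cannot return to $\rho_0(t)$, a legal pair yields two successive configurations of the machine. Hence every forward orbit of $\nu$ yields a run.

\begin{lemma}\label{many}
If the machine has uncountably many infinite runs from one configuration with finite values, then $\KK$ has no weakly universal member.
\end{lemma}

\begin{proof}
Code each such run as follows. Take $\omega$, with $\sigma$ the successor function, together with new elements $t_0,t_1,\dots$. Give $t_i$ the $i$th state of the run, let $\rho_0(t_i)=0$, and let $\rho_j(t_i)$ be the value of counter $j$ at step $i$. Let $N$ consist of the pairs $(t_i,t_{i+1})$. This structure lies in $\KK$.

Suppose two of these structures embed in a member of $\KK$ with the same image of $t_0$. By (K3) the images of all the $t_i$ agree. By (K1) the two runs have the same sequence of states, so they coincide. Thus a countable member of $\KK$ contains only countably many of these structures.
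\end{proof}

\begin{lemma}\label{few}
If the machine has only countably many runs, then $\KK$ has a weakly universal member.
\end{lemma}

\begin{proof}
By an \emph{algebra} we mean a countable set with states and partial functions $\sigma,\sigma^{-1},\rho_j,\nu$, having no fixed points, such that (K1) and (K2) hold and $(t,\nu(t))$ is legal whenever $\nu(t)$ is defined. A \emph{subalgebra} is a subset closed under these functions wherever they are defined. Legality is the same whether computed in an algebra or in a subalgebra. The union of two algebras over a common subalgebra is an algebra with both as subalgebras, and the union of a chain of algebras is an algebra.

There are only countably many finitely generated algebras, up to isomorphism. Indeed, by (K2) and legality, such an algebra consists of the forward $\nu$-orbits of the generators, and the two-sided $\sigma$-orbits of the generators and their pointers. It is determined by the following data:
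\begin{itemize}
\item these finitely many $\sigma$-orbits, each a path (finite or infinite) or a cycle, with the finitely many marked points;
\item the states and pointers of the generators;
\item the run along each $\nu$-orbit, which determines all later pointers on that orbit;
\item taking the $\nu$-orbits in order, the first time each reaches an element already listed, and which element that is.
\end{itemize}
Each item has countably many possibilities.

By repeated amalgamation we can therefore build a countable algebra $A$ with the following property. Whenever $E$ is a finitely generated subalgebra of a finitely generated algebra $E'$, every isomorphism of $E$ onto a subalgebra of $A$ extends to an isomorphism of $E'$ onto a subalgebra of $A$. There are only countably many such tasks at each stage of the construction. Every algebra is the union of a chain of finitely generated subalgebras, and hence is isomorphic to a subalgebra of $A$.

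For distinct $t,t'\in A$, let $N(t,t')$ hold if $t'=\nu(t)$ or if $(t,t')$ is not legal. This makes $A$ a member of $\KK$. Given $B\in\KK$, regard $B$ as an algebra and identify it with a subalgebra of $A$. If $N(t,t')$ holds in $B$, then either $t'=\nu(t)$, or the pair is illegal in both $B$ and $A$. So the inclusion also preserves $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{undec}]
Given a primitive recursive tree $S$, apply Lemma \ref{program}, form the class $\KK$, and compute $\CC$ by Proposition \ref{code}. If $S$ has no infinite branch, then Lemma \ref{few} gives a strongly universal $\CC$-free graph. If $S$ has an infinite branch, then by Lemma \ref{many} there is not even a weakly universal one. Well-foundedness of primitive recursive trees is $\Pi^1_1$-complete \cite{sacks}. So both problems are $\Pi^1_1$-hard, and in particular undecidable.

For the upper bound, being a countable existentially complete $\CC$-free graph is an arithmetical condition, uniformly in $\CC$. So the set of types in Fact \ref{css}(2) is uniformly $\Sigma^1_1$. By the effective perfect set theorem \cite{sacks}, a $\Sigma^1_1$ set is countable if and only if all its members are hyperarithmetical. This is a $\Pi^1_1$ condition.
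\end{proof}

\section{What remains}\label{s:left}

We have not classified all single connected constraints. Theorem \ref{solid} reduces that problem to graphs with complete blocks. Among these, Fact \ref{tree} treats the trees, Theorem \ref{hairy} treats the hairy balls, and Proposition \ref{isolate} shows that every cluster of a favorable constraint is favorable. The Pathlike Conjecture of \cite{cs16}, which was shown there to imply solidity, is not settled here.

The sets constructed for Theorem \ref{undec} have many members, some with incomplete blocks. So that theorem does not determine whether the problem is decidable for a single constraint, or for a finite set of trees.

\end{document}
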